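\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\HH{\mathbb H}
\def\DD{\mathbb D}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\NC{\mathcal{NC}}
\def\FC{\mathcal{C}^\dagger}

\begin{document}

\title{Subgroups of big mapping class groups without loxodromic elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an orientable surface of finite genus at least two, such as a closed surface minus a Cantor set. Its mapping class group and its group of $C^1$ diffeomorphisms act on Gromov-hyperbolic graphs of curves. We prove that a subgroup of either group is left-orderable if it has no loxodromic element and maps trivially to the mapping class group of the closed-up surface. As a consequence, amenable subgroups are virtually locally indicable, and zero entropy groups of $C^1$ diffeomorphisms of a closed surface of genus at least two are virtually left-orderable.
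\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

On the plane minus a Cantor set, the isolated puncture does two jobs. It is the base point of the rays in the ray graph, which is Gromov-hyperbolic \cite{Bavard}. It also carries a circle on which the mapping class group acts faithfully \cite{Calegari,CC}. Bavard and Walker \cite{BW} connected the two by showing that the Gromov boundary of the ray graph is a quotient of a subset of this circle.

One reason to study such a boundary is to understand subgroups. A group of isometries of a hyperbolic space contains a loxodromic element, has bounded orbits, or fixes a boundary point. For surfaces of finite type, Ivanov's description of the subgroups without pseudo-Anosov elements \cite{Ivanov} underlies the Tits alternative \cite{Ivanov,McCarthy}. For big mapping class groups the Tits alternative usually fails \cite{LL,Allcock}, and it is natural to ask what replaces it.

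On a closed surface minus a Cantor set there is still a hyperbolic graph, the graph of nonseparating curves \cite{AV,Rasmussen}, but no puncture is available to provide a circle. The same is true for groups of diffeomorphisms of a closed surface, which act on the fine curve graph \cite{BHW}. In this paper we show that in genus at least two, a subgroup without loxodromic elements produces a one-dimensional action by itself.

\subsection{Results}

Precise definitions appear in Section~\ref{section:half_planes}. Let $S$ be a connected orientable surface without boundary, of finite genus at least two. It is the complement of a closed totally disconnected set, possibly empty, in a closed surface $\Sigma$. We let $\Mod(S)$ act on the nonseparating curve graph of $S$, and we let the group $\Diff^1(S)$ of orientation-preserving $C^1$ diffeomorphisms act on the fine curve graph of $\Sigma$. Both groups map to $\Mod(\Sigma)$, and we denote the kernels by $\Mod_0(S)$ and $\Diff^1_0(S)$. Our main result is the following (Theorems~\ref{theorem:diffeo} and~\ref{theorem:mapping_classes}).

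\begin{quote}
\emph{Every subgroup of $\Mod_0(S)$ or of $\Diff^1_0(S)$ which contains no loxodromic element is left-orderable.}
\end{quote}

No assumption is made on the set of ends or on the subgroup, which may have unbounded orbits in the graph. The conclusion is optimal. If $S$ is $\Sigma$ minus a Cantor set, then the countable groups which occur in $\Mod_0(S)$ without loxodromic elements are exactly the countable left-orderable groups (Corollary~\ref{corollary:converse}).

We deduce a form of the Tits alternative. A subgroup of $\Mod(S)$ or $\Diff^1(S)$ is virtually left-orderable, contains a nonabelian free group, or virtually has a homogeneous quasimorphism which is not a homomorphism (Theorem~\ref{theorem:alternative}). In particular \emph{every amenable subgroup is virtually locally indicable}. For $\Sigma$ minus a Cantor set, this determines the countable amenable subgroups of the mapping class group up to finite index (Corollary~\ref{corollary:amenable}).

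We also obtain that \emph{a group of $C^1$ diffeomorphisms of $\Sigma$ either contains an element of positive entropy or is virtually left-orderable} (Theorem~\ref{theorem:entropy}). Finally, lattices in simple groups of higher rank have finite image in $\Mod(S)$ and in $\Diff^1(S)$, whether or not $S$ is compact (Corollary~\ref{corollary:lattices}).

We do not treat genus zero or one, and we do not know whether quasimorphisms can be removed from the alternative. Some restriction on the surface is needed: the group $\Q/\Z$ embeds in the mapping class group of the plane minus a Cantor set \cite{CC}.

The closest earlier results start from an invariant object which is given in advance. Short and Wiest \cite{SW}, following Nielsen and Thurston, order mapping class groups using a boundary component. Calegari \cite{Calegari} circularly orders groups of $C^1$ diffeomorphisms of the plane using a bounded orbit. We use their ways of passing from an invariant boundary to an order, including the use of Thurston stability in \cite{Calegari,CR}. Our contribution is to construct the boundary from the absence of loxodromic elements. The half-planes we use are a variant of the crossing numbers of \cite{BHMMW}. Individual loxodromic homeomorphisms were characterized by Guih\'eneuf and Militon \cite{GM}, and Franks and Handel \cite{FH} studied zero entropy and indicability for area-preserving diffeomorphisms of the sphere. For lattices, see \cite{FM} for mapping class groups of finite type and \cite{BFH,BDZ} for diffeomorphisms of compact manifolds.

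\subsection{Outline}

In Section~\ref{section:half_planes}, we associate to each curve a chain of half-planes in the universal cover of $\Sigma$, and show that nearby curves have interleaved chains. In Section~\ref{section:homeos}, we use these chains to trap the orbit of a disk in a proper simply connected domain, and we order diffeomorphisms by its prime ends. Section~\ref{section:mapping_classes} carries out the construction up to isotopy, where the prime ends are replaced by the boundary of a covering surface. Section~\ref{section:applications} contains the applications.

\section{Curves and half-planes}\label{section:half_planes}

\subsection{The surface and its covers}\label{section:covers}

By the classification of surfaces \cite{Richards}, we can write $S=\Sigma-E$, where $\Sigma$ is closed and $E$ is closed and totally disconnected. Every homeomorphism of $S$ extends to $\Sigma$. This defines the maps to $\Mod(\Sigma)$. We write $\Homeo_0(\Sigma)$ for the group of homeomorphisms isotopic to the identity, so that $\Diff^1_0(S)\subseteq\Homeo_0(\Sigma)$.

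Fix a hyperbolic metric on $\Sigma$. We view its universal cover $\HH$ as the open unit disk, with deck group $\pi$. Let $\hat E\subseteq\HH$ be the preimage of $E$, and let $\hat S=\HH-\hat E$. Then $\hat S$ is connected, and every compact subset of $\HH$ lies in a closed disk whose boundary is in $\hat S$.

Each $f\in\Homeo_0(\Sigma)$ has a unique lift to $\HH$ which commutes with $\pi$. This lift extends by the identity to $\partial\HH$. Lifting is an injective homomorphism, and we denote the lift by $f$ as well. Isotopies of $S$ lift to $\hat S$, so $\Mod_0(S)$ acts on $\hat S$ up to isotopy and on $\hat E$ by homeomorphisms.

We also fix a complete hyperbolic metric of the first kind on $S$, and pull it back to $\hat S$, where it is again of the first kind. To keep the two metrics apart, we say that geodesics of this second metric are \emph{taut}. Let $\DD$ be the universal cover of $S$ and of $\hat S$. We use the following standard fact \cite{CaCo}. Each lift to $\DD$ of a homeomorphism of $S$ extends to a homeomorphism of $\DD\cup\partial\DD$. Its boundary values are unchanged by lifted isotopies, and they determine the mapping class.

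\subsection{The graphs}

The \emph{nonseparating curve graph} $\NC(S)$ has a vertex for each isotopy class of nonseparating simple closed curves in $S$. We identify each class with its taut representative, which is essential in $\Sigma$. The \emph{fine curve graph} $\FC(\Sigma)$ has a vertex for each essential simple closed curve in $\Sigma$. In both graphs, edges join disjoint curves. Both are connected and Gromov-hyperbolic \cite{AV,Rasmussen,BHW}.

An isometry $u$ is \emph{loxodromic} if $\lim_n d(a,u^na)/n>0$. For mapping classes this always refers to $\NC(S)$, and for homeomorphisms to $\FC(\Sigma)$.

\begin{lemma}\label{lemma:almost_fixed}
There is an integer $C\ge1$ with the following property. Let $H$ be a group of automorphisms of one of these graphs with no loxodromic element. For every finite set $F\subseteq H$, there is a vertex $a$ such that $d(a,ua)\le C$ for all $u\in F$.
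\end{lemma}
\begin{proof}
Breuillard and Fujiwara \cite[Theorem 1.4]{BF} prove that there is an absolute constant $K$ such that, if $F$ is a finite set of isometries of a geodesic $\delta$-hyperbolic space and no element of $F\cup F^2$ is loxodromic, then
\[
\inf_x\max_{u\in F}d(x,ux)\le K\delta .
\]
Every point of the graph is within $1/2$ of a vertex, so any integer $C\ge K\delta+2$ works.
\end{proof}

The vertex $a$ depends on $F$, and it may go to infinity as $F$ grows. What matters is that $C$ does not depend on $F$. We fix $C$ for the rest of the paper.

\subsection{Chains of half-planes}

Choose $\gamma\in\pi$ whose closed geodesic crosses every simple closed geodesic of $\Sigma$ transversely. Let $\gamma^-$ and $\gamma^+$ be its repelling and attracting points, and let $I$ be a half-open fundamental segment for $\gamma$ on its axis. For each simple closed geodesic $\alpha$ of $\Sigma$, choose once and for all a lift $\tilde\alpha$ which crosses the axis in $I$.

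\begin{definition}
Let $a$ be an essential simple closed curve in $\Sigma$, homotopic to the geodesic $\alpha$. There is a unique lift of $a$ to $\HH$ with the same endpoints as $\tilde\alpha$. This line bounds two closed half-planes in $\HH$. Let $P_0(a)$ be the one on the side of $\gamma^+$, and set $P_i(a)=\gamma^iP_0(a)$ for $i\in\Z$.
\end{definition}

\begin{lemma}\label{lemma:interleaved}
The half-planes have the following properties.
\begin{enumerate}
\item If $a$ and $b$ are disjoint or equal, then $P_{i+1}(b)\subseteq P_i(a)$.
\item Any compact set is contained in $P_i(a)$ for $i\ll0$ and is disjoint from $P_i(a)$ for $i\gg0$.
\item If $f\in\Homeo_0(\Sigma)$, then $f(P_i(a))=P_i(f(a))$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we may take $i=0$. The geodesics $\alpha$ and $\beta$ homotopic to $a$ and $b$ are disjoint or equal. The lift $\gamma\tilde\beta$ crosses the axis in $\gamma I$, so it does so strictly after $\tilde\alpha$. These two lifts are therefore disjoint, and they share no endpoint because they cover closed geodesics. Hence the closed arc of $\partial\HH$ bounding $P_1(b)$ lies in the interior of the arc bounding $P_0(a)$. The frontiers of $P_1(b)$ and $P_0(a)$ are distinct lifts of disjoint or equal simple curves, so they are disjoint. This gives $P_1(b)\subseteq P_0(a)$.

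For (2), the closure of $P_0(a)$ in the closed disk misses $\gamma^-$, and the closure of its complement misses $\gamma^+$. So the claim follows from the north-south dynamics of $\gamma$. Finally, (3) holds because $f$ commutes with $\gamma$ and fixes $\partial\HH$ pointwise.
\end{proof}

The next lemma is the key to both constructions. It applies in either graph.

\begin{lemma}\label{lemma:barrier}
Let $Z\subseteq\HH$ be compact and nonempty, and let $a$ be a vertex. There is an integer $j$ such that:
\begin{enumerate}
\item $P_j(a)$ meets $\gamma^{C+1}Z$;
\item $P_j(b)$ is disjoint from $\gamma^{-i}Z$ for every $i\ge0$ and every vertex $b$ with $d(a,b)\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k$ be the largest integer such that $P_k(a)$ meets $Z$, and set $j=k+C+1$. Translating by $\gamma^{C+1}$ gives (1). Applying Lemma~\ref{lemma:interleaved}(1) along a path from $a$ to $b$ gives $P_j(b)\subseteq P_{k+1}(a)$. Moreover,
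\[
P_{k+1}(a)\cap\gamma^{-i}Z=\gamma^{-i}\bigl(P_{k+1+i}(a)\cap Z\bigr)=\emptyset .
\]
This proves (2).
\end{proof}

Note that $j$ depends on $a$, but the compact set $\gamma^{C+1}Z$ does not.

\subsection{Orders}\label{section:orders}

A group is \emph{left-orderable} if it has a total order which is invariant under left multiplication. It is \emph{locally indicable} if each of its nontrivial finitely generated subgroups surjects onto $\Z$. We use the following facts; see \cite{DNR}.
\begin{itemize}
\item A group is left-orderable if all its finitely generated subgroups are.
\item Torsion-free abelian groups and subgroups of $\Homeo^+(\R)$ are left-orderable. An extension of left-orderable groups is left-orderable. Every countable left-orderable group embeds in $\Homeo^+(\R)$.
\item If a group acts on a totally ordered set preserving the order, and the stabilizer of some point is left-orderable, then the group is left-orderable.
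\item Locally indicable groups are left-orderable \cite{BH}. Amenable left-orderable groups are locally indicable \cite{Morris}.
\end{itemize}

\section{Groups of homeomorphisms}\label{section:homeos}

\subsection{An invariant domain}

We recall some facts about prime ends \cite{Pommerenke}. Let $U\subseteq\HH$ be a simply connected domain, and let $\overline U$ be its closure in the plane containing the unit disk. An orientation-preserving homeomorphism of $\overline U$ which preserves $U$ induces an orientation-preserving homeomorphism of the circle of prime ends. A path in $U$ which lands at a point of $\overline U-U$ converges to a prime end, and this prime end determines the landing point. Two such paths converge to the same prime end if points tending to their ends can be joined in $U$ by arcs whose Euclidean diameters tend to zero.

\begin{proposition}\label{prop:domain}
Let $H\subseteq\Homeo_0(\Sigma)$ be finitely generated and without loxodromic elements. Then $H$ preserves a simply connected domain $U\subsetneq\HH$, and it fixes the prime end of a path in $U$ landing at $\gamma^-$.
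\end{proposition}
\begin{proof}
Choose a closed round disk $Z\subseteq\HH$ whose interior $Z^\circ$ meets its images under $\gamma$ and under each generator of $H$. Set
\[
U_0=\bigcup_{u\in H,\ i\ge0}u\gamma^{-i}Z^\circ .
\]
This set is open, connected and $H$-invariant, and $\gamma^{-1}U_0\subseteq U_0$. Let $U$ be the union of $U_0$ with the interiors of all the Jordan curves in $U_0$. Then $U$ is an $H$-invariant simply connected domain.

We claim that $U$ does not contain $\gamma^{C+1}Z$. Suppose it does. By compactness, there is a finite set $F\subseteq H$ such that each point of $\gamma^{C+1}Z$ lies in
\[
Z_F=\bigcup_{u\in F,\ i\ge0}u\gamma^{-i}Z
\]
or inside a Jordan curve contained in $Z_F$. Take $a$ from Lemma~\ref{lemma:almost_fixed} and $j$ from Lemma~\ref{lemma:barrier}. For $u\in F$ we have $d(a,u^{-1}a)\le C$, so $P_j(u^{-1}a)$ misses every $\gamma^{-i}Z$ with $i\ge0$. Applying $u$, we find that $P_j(a)$ misses $Z_F$. Since $P_j(a)$ is connected and unbounded, it also misses the interior of every Jordan curve in $Z_F$. But $P_j(a)$ meets $\gamma^{C+1}Z$. This contradiction proves the claim, so $U\ne\HH$.

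Now pick $x\in U_0$ and a path $\sigma$ in $U_0$ from $x$ to $\gamma^{-1}x$. The concatenation $\rho$ of the paths $\gamma^{-i}\sigma$ for $i\ge0$ lands at $\gamma^-$. So does $u\rho$ for each $u\in H$. Let $\tau$ be a path in $U_0$ from $x$ to $ux$. The paths $\gamma^{-i}\tau$ lie in $U$, join $\rho$ to $u\rho$, and shrink to the point $\gamma^-$. Hence $\rho$ and $u\rho$ converge to the same prime end.
\end{proof}

\begin{corollary}\label{corollary:line}
Let $H\subseteq\Homeo_0(\Sigma)$ be finitely generated and without loxodromic elements. Then $H$ has an orientation-preserving action on $\R$ such that the stabilizer of some point of $\R$ fixes a point of $\hat S$. In particular, $H$ acts nontrivially on $\R$ or has a global fixed point in $\Sigma$.
\end{corollary}
\begin{proof}
The group $H$ acts on the line obtained by deleting the fixed prime end from the circle of prime ends of $U$. If $U$ contained $\hat S$, then it would be all of $\HH$, because it is simply connected. As $\hat S$ is connected and dense, it therefore contains a frontier point of $U$. Follow a short segment from a nearby point of $U$ towards this frontier point, stopping when it first leaves $U$. We get a path landing at a point $x\in\hat S$. Its prime end is not the deleted one, and every element which fixes this prime end fixes $x$.
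\end{proof}

\subsection{Diffeomorphisms}

For diffeomorphisms, the stabilizer left over in Corollary~\ref{corollary:line} can be ordered by a standard argument; compare \cite{Calegari,CR}.

\begin{lemma}\label{lemma:stabilizer}
The stabilizer in $\Diff^1_0(S)$ of a point $x\in\hat S$ is left-orderable.
\end{lemma}
\begin{proof}
Replace $x$ by its circle of tangent directions in the closed disk $\HH\cup\partial\HH$. The stabilizer acts on the resulting closed annulus and fixes the outer boundary pointwise. Each element has a unique lift to the universal cover of the annulus which fixes the outer boundary line pointwise. These lifts give an action on the inner boundary line. On the kernel of this action, the derivative at $x$ is a positive scalar, which defines a homomorphism to $\R_{>0}$. It therefore suffices to order the group of elements which fix $x$ with derivative equal to the identity.

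Let $L$ be a nontrivial finitely generated subgroup of this group. The set of points of $\hat S$ fixed by $L$ with trivial derivative is nonempty, closed and proper. Since $\hat S$ is connected, this set has a frontier point, and the group of germs of $L$ at that point is nontrivial. Thurston's stability theorem \cite{Thurston} says that a nontrivial finitely generated group of $C^1$ germs with trivial derivative surjects onto $\Z$. Thus our group is locally indicable, and hence left-orderable.
\end{proof}

\begin{theorem}\label{theorem:diffeo}
Every subgroup of $\Diff^1_0(S)$ without loxodromic elements is left-orderable.
\end{theorem}
\begin{proof}
We may assume that the subgroup is finitely generated. By Corollary~\ref{corollary:line} and Lemma~\ref{lemma:stabilizer}, it acts on $\R$ preserving the order, and some point has a left-orderable stabilizer.
\end{proof}

\begin{remark}
Theorem~\ref{theorem:diffeo} is false for homeomorphisms. The homeomorphisms supported in a disk fix a curve, and Hyde \cite{Hyde} proved that they form a group which is not left-orderable.
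\end{remark}

\section{Groups of mapping classes}\label{section:mapping_classes}

\subsection{Outline}

A group of mapping classes does not act on $\HH$, so we cannot use prime ends directly. Instead, we build an increasing sequence of disks with taut boundary, which plays the role of $U$. The cover of $\hat S$ carrying these disks has a nonempty ideal boundary. We will order this boundary and let the group act on it. If $E$ is empty then $\Mod_0(S)$ is trivial, so we assume in this section that $E$ is nonempty.

\subsection{Taut disks}

A \emph{taut disk} is a closed disk in $\HH$ whose boundary is a taut simple closed curve in $\hat S$.

\begin{lemma}\label{lemma:straighten}
Let $D\subseteq\HH$ be a closed disk with boundary in $\hat S$ which contains at least two points of $\hat E$. Then $\partial D$ is isotopic in $\hat S$ to the boundary of a unique taut disk $D^*$, and $D^*\cap\hat E=D\cap\hat E$. Moreover:
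\begin{enumerate}
\item If $D'$ is another such disk and $D\subseteq D'$, then $D^*\subseteq (D')^*$.
\item If $a$ is a nonseparating curve in $S$ with taut representative $a^*$, and $D$ misses $P_i(a)$, then $D^*$ misses $P_i(a^*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each side of $\partial D$ contains at least two points of $\hat E$. So $\partial D$ is neither trivial nor homotopic into a cusp, and it has a unique taut representative. An isotopy in $\hat S$ does not move a curve or a line across a point of $\hat E$.

In (1), we can enlarge $D'$ slightly so that the two boundaries are disjoint. In both (1) and (2), the lifts to $\DD$ of the two frontiers are then disjoint, so their endpoints are unlinked. Hence the taut frontiers are disjoint or equal. The points of $\hat E$ on each side are unchanged, which gives the stated positions. Here we use that two distinct taut curves cannot bound an annulus in $\hat S$.
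\end{proof}

If $u\in\Mod_0(S)$ is represented by $f$, and $D$ is a taut disk, we set $uD=f(D)^*$. This defines an action on taut disks which commutes with $\pi$ and preserves inclusion. By Lemmas~\ref{lemma:interleaved}(3) and~\ref{lemma:straighten}(2), if $D$ misses $P_i(a)$ for a vertex $a$ of $\NC(S)$, then $uD$ misses $P_i(ua)$.

From now on, $H\subseteq\Mod_0(S)$ is finitely generated and has no loxodromic element.

\begin{lemma}\label{lemma:disks}
There are taut disks $D_0\subseteq D_1\subseteq\cdots$ such that:
\begin{enumerate}
\item $D_0$ meets $\gamma D_0$;
\item for every $n$ and every $g\in H\cup\{\gamma^{-1}\}$, there is an $m$ with $gD_n\subseteq D_m$;
\item no $D_n$ contains $\gamma^{C+1}D_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a finite symmetric generating set of $H$ and a point $e\in\hat E$. Choose a taut disk $D_0$ containing $e$, $\gamma e$, and $se$ for every generator $s$. Then (1) holds.

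Let $M_n\subseteq H\times\langle\gamma\rangle$ be the set of products of at most $n$ factors, each of which is a generator of $H$ or $\gamma^{-1}$. The disks $gD_0$ and $gsD_0$ share the point $gse$, and the disks $gD_0$ and $g\gamma^{-1}D_0$ share the point $ge$. So the union of the disks $gD_0$ for $g\in M_n$ is connected. Take a thin regular neighborhood of this union, add its bounded complementary components, and straighten the resulting disk. Call the result $D_n$.

By Lemma~\ref{lemma:straighten}(1), $D_n$ is the smallest taut disk containing $gD_0$ for all $g\in M_n$. Hence the sequence is increasing. If $gM_n\subseteq M_m$, then minimality gives $D_n\subseteq g^{-1}D_m$, which proves (2).

For (3), let $F$ be the projection of $M_n$ to $H$. Take $a$ from Lemma~\ref{lemma:almost_fixed}, and take $j$ from Lemma~\ref{lemma:barrier} with $Z=D_0$. For $u\in F$ and $i\ge0$, the disk $\gamma^{-i}D_0$ misses $P_j(u^{-1}a)$, so $u\gamma^{-i}D_0$ misses $P_j(a)$. The half-plane $P_j(a)$ is closed, connected and unbounded. It therefore misses the filled neighborhood used to define $D_n$, and by Lemma~\ref{lemma:straighten}(2) it misses $D_n$. But it meets $\gamma^{C+1}D_0$.
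\end{proof}

\subsection{A cover with boundary}

We regard $\pi_1(\hat S)$ as a group of deck transformations of $\DD$. If $D$ is a taut disk, a \emph{sheet} over $D$ is a component of the preimage of $D-\hat E$ in $\DD$. A sheet is convex, and its sides are axes of elements of its stabilizer. It contains the axis of every hyperbolic element of its stabilizer. Two distinct sheets over $D$ are disjoint, so their stabilizers have no hyperbolic element in common.

Choose sheets $\tilde D_0\subseteq\tilde D_1\subseteq\cdots$ over the disks of Lemma~\ref{lemma:disks}. Let $\Lambda_n\subseteq\pi_1(\hat S)$ be the stabilizer of $\tilde D_n$, and let $\Lambda=\bigcup_n\Lambda_n$. Let $\Omega\subseteq\partial\DD$ be the complement of the limit set of $\Lambda$.

\begin{lemma}\label{lemma:second_kind}
The set $\Omega$ is nonempty, and each $\tilde D_n$ lies in the convex hull of the limit set of $\Lambda$.
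\end{lemma}
\begin{proof}
The union of the sheets $\tilde D_n$ is convex and $\Lambda$-invariant. If $\Omega$ were empty, this union would be all of $\DD$. Any compact subset of $\DD$ would then lie in a polygon with vertices in a single $\tilde D_n$, and hence in that sheet. Applying this to a segment covering $\partial(\gamma^{C+1}D_0)$, we would get $\gamma^{C+1}D_0\subseteq D_n$. This contradicts Lemma~\ref{lemma:disks}(3).

Next, suppose that $\tilde D_n$ meets one of the open half-planes complementary to the convex hull. The sides of $\tilde D_n$ lie in the hull, so $\tilde D_n$ contains this half-plane. Since $\hat S$ is of the first kind, the half-plane contains the axis of some element of $\pi_1(\hat S)$. This element preserves $\tilde D_n$, so it belongs to $\Lambda$ and its axis is in the hull. This is a contradiction.
\end{proof}

Each element of $H$ is represented by a homeomorphism of $\hat S$, as in Section~\ref{section:covers}. By a \emph{lift} of the element we mean a lift of such a homeomorphism to $\DD$, and we identify two lifts which agree on $\partial\DD$. Let $\hat H$ be the group of lifts of elements of $H$ which normalize $\Lambda$.

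\begin{lemma}\label{lemma:lifts}
There is an exact sequence $1\to\Lambda\to\hat H\to H\to1$.
\end{lemma}
\begin{proof}
We first observe the following.
\begin{itemize}
\item[$(*)$] If $g\in\pi_1(\hat S)$ conjugates a hyperbolic element of $\Lambda$ into $\Lambda$, then $g\in\Lambda$.
\end{itemize}
Indeed, for large $m$ the axis of the conjugate lies in both $\tilde D_m$ and $g\tilde D_m$, so $g\in\Lambda_m$. In particular, the kernel of $\hat H\to H$ is $\Lambda$.

Let $u\in H$. Any lift of $u$ conjugates the stabilizer of a sheet over a taut disk $D$ to the stabilizer of a sheet over $uD$. Choose $m$ with $uD_0\subseteq D_m$. After composing with a deck transformation, we obtain a lift $\hat u$ with $\hat u\Lambda_0\hat u^{-1}\subseteq\Lambda_m$.

Given $n$, take $m'\ge m$ with $uD_n\subseteq D_{m'}$. Then $\hat u\Lambda_n\hat u^{-1}$ stabilizes some sheet over $D_{m'}$. This group shares hyperbolic elements with $\Lambda_{m'}$, so that sheet is $\tilde D_{m'}$. Hence $\hat u\Lambda\hat u^{-1}\subseteq\Lambda$.

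In the same way, we find a lift $\hat v$ of $u^{-1}$ with $\hat v\Lambda\hat v^{-1}\subseteq\Lambda$. By $(*)$, the deck transformation $\hat u\hat v$ lies in $\Lambda$. It follows that $\hat u\Lambda\hat u^{-1}=\Lambda$, so $\hat u\in\hat H$.
\end{proof}

Consider the oriented surface with boundary
\[
Y=(\DD\cup\Omega)/\Lambda,\qquad \partial Y=\Omega/\Lambda .
\]
By Lemma~\ref{lemma:lifts}, the group $H$ acts on $\partial Y$. Each element acts as the restriction of an orientation-preserving homeomorphism of $Y$.

\begin{lemma}\label{lemma:boundary_stabilizer}
The stabilizer in $H$ of any point of $\partial Y$ is left-orderable.
\end{lemma}
\begin{proof}
Choose a point of $\Omega$ above the given point. Since $\Lambda$ acts freely on $\Omega$, its stabilizer in $\hat H$ maps isomorphically onto the stabilizer in $H$. This subgroup of $\hat H$ acts faithfully on the circle $\partial\DD$, preserves its orientation, and fixes a point. It is therefore a subgroup of $\Homeo^+(\R)$.
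\end{proof}

\subsection{Ordering the boundary}

\begin{lemma}\label{lemma:boundary_order}
There is an $H$-invariant total order on $\partial Y$.
\end{lemma}
\begin{proof}
The quotient $\tilde D_n/\Lambda_n$ is a copy of $D_n-\hat E$ embedded in $Y$. These copies are nested, and by Lemma~\ref{lemma:second_kind} they lie in the convex core, which is closed in $Y$ and misses $\partial Y$. Let $N$ be the surface obtained from $Y$ by putting back the points of $D_n\cap\hat E$ for all $n$. We can now regard each $D_n$ as a subset of $N$. The covering map from the interior of $Y$ to $\hat S$ extends to a continuous map from the interior of $N$ to $\HH$.

Any loop in $N$ can be pushed off the added points, which form a closed totally disconnected set. As $\Lambda=\bigcup_n\Lambda_n$, the loop can then be homotoped into some $D_n$. So $N$ is simply connected, and it is homeomorphic to a closed disk minus a closed subset of its boundary circle.

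Fix $m$. By Lemma~\ref{lemma:disks}(2), each disk $\gamma^{-i}D_m$ with $i\ge0$ lies in some $D_n$, so it is a subset of $N$. These disks leave every compact subset of $N$ as $i\to\infty$. Indeed, they lie in a closed subset of $N$ which misses $\partial N$, and their images leave every compact subset of $\HH$.

Consecutive disks $\gamma^{-i}D_0$ intersect, so this chain of disks converges to an end of $N$. Cutting the boundary circle at that end gives a total order on $\partial N=\partial Y$. Explicitly, given distinct points $y,y'\in\partial Y$, choose a properly embedded arc $\alpha$ in $Y$ from $y$ to $y'$. It separates $N$. We have $y<y'$ if and only if $\gamma^{-i}D_0$ lies on the left of $\alpha$ for all large $i$.

It remains to prove invariance. Let $u\in H$, and let $f:Y\to Y$ be induced by a lift of $u$ in $\hat H$. Suppose that $y<y'$, and let $\alpha$ be as above. Write $z_i=\partial(\gamma^{-i}D_0)$. For large $i$, the curve $z_i$ is on the left of $\alpha$, so $f(z_i)$ is on the left of $f(\alpha)$.

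The curve $f(z_i)$ is homotopic in $Y$ to $z_i'=\partial(\gamma^{-i}uD_0)$. Indeed, the two curves have homotopic projections to $\hat S$. The corresponding hyperbolic elements of $\Lambda$ are thus conjugate in $\pi_1(\hat S)$, and by $(*)$ they are conjugate in $\Lambda$.

Choose $m$ such that $D_m$ contains $uD_0$. The disk $\gamma^{-i}D_m$ contains both $z_i'$ and $\gamma^{-i}D_0$, and it misses $f(\alpha)$ for large $i$. Two homotopic essential curves which miss a separating arc lie on the same side of it, because the fundamental group is the free product of those of the two sides. So $z_i'$ is on the left of $f(\alpha)$, and therefore so is $\gamma^{-i}D_0$. This shows that $uy<uy'$.
\end{proof}

\begin{theorem}\label{theorem:mapping_classes}
Every subgroup of $\Mod_0(S)$ without loxodromic elements is left-orderable.
\end{theorem}
\begin{proof}
It suffices to treat a finitely generated subgroup $H$. It acts on the set $\partial Y$, which is nonempty (Lemma~\ref{lemma:second_kind}). The action preserves a total order (Lemma~\ref{lemma:boundary_order}) and has left-orderable stabilizers (Lemma~\ref{lemma:boundary_stabilizer}).
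\end{proof}

The converse uses the same suspension as the planar construction in \cite{CC}.

\begin{corollary}\label{corollary:converse}
Let $S$ be $\Sigma$ minus a Cantor set. A countable group is isomorphic to a subgroup of $\Mod_0(S)$ without loxodromic elements if and only if it is left-orderable.
\end{corollary}
\begin{proof}
One direction is Theorem~\ref{theorem:mapping_classes}. Conversely, a countable left-orderable group acts faithfully on $[0,1]$ by increasing homeomorphisms. Blow up a countable dense invariant subset of $(0,1)$ into intervals. The new action has an invariant Cantor set on which it is faithful. Regard the interval as a diagonal of a square, and extend the action by coning to the other two vertices. It is then the identity on the boundary of the square.

Embed the square in $\Sigma$ and extend by the identity. Since all Cantor sets in $\Sigma$ have homeomorphic complements, we obtain a homomorphism to $\Mod_0(S)$. It is injective because the action on the ends is faithful. Its image fixes a nonseparating curve outside the square, so it has no loxodromic element.
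\end{proof}

\section{Applications}\label{section:applications}

\subsection{A Tits alternative}

We use Gromov's classification of actions on a geodesic hyperbolic space, in the following form \cite[Section 3]{CCMT}. If a group contains a loxodromic element, then either it contains a nonabelian free group, or a subgroup of index at most two fixes a point of the Gromov boundary. A group fixing a boundary point has a \emph{Busemann quasimorphism}. This is a homogeneous quasimorphism to $\R$ which is nonzero exactly on the loxodromic elements.

\begin{theorem}\label{theorem:alternative}
Let $H$ be a subgroup of $\Mod(S)$ or of $\Diff^1(S)$. Then at least one of the following holds.
\begin{enumerate}
\item $H$ is virtually left-orderable.
\item $H$ contains a nonabelian free group.
\item A subgroup of finite index in $H$ has a homogeneous quasimorphism which is not a homomorphism.
\end{enumerate}
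\end{theorem}
\begin{proof}
Suppose that (2) and (3) fail. The image of $H$ in $\Mod(\Sigma)$ contains no nonabelian free group, so it is virtually free abelian \cite{Ivanov,McCarthy}. Passing to a subgroup of finite index, we may assume that this image is free abelian. We may also assume that $H$ either has no loxodromic element or fixes a boundary point of the relevant graph.

Let $\beta$ be zero in the first case and the Busemann quasimorphism in the second. Since (3) fails, $\beta$ is a homomorphism. Consider the product homomorphism
\[
H\to\Mod(\Sigma)\times\R .
\]
Its image is torsion-free abelian. Its kernel lies in $\Mod_0(S)$ or $\Diff^1_0(S)$ and has no loxodromic element, so it is left-orderable by Theorem~\ref{theorem:mapping_classes} or~\ref{theorem:diffeo}. Hence $H$ is left-orderable.
\end{proof}

\begin{corollary}\label{corollary:amenable}
Every amenable subgroup of $\Mod(S)$ or of $\Diff^1(S)$ is virtually locally indicable. If $S$ is $\Sigma$ minus a Cantor set, then a countable amenable group has a subgroup of finite index which embeds in $\Mod(S)$ if and only if it is virtually locally indicable.
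\end{corollary}
\begin{proof}
An amenable group contains no nonabelian free group, and its homogeneous quasimorphisms are homomorphisms. The same is true of its subgroups. So Theorem~\ref{theorem:alternative} gives a left-orderable subgroup of finite index, which is locally indicable by \cite{Morris}. The converse follows from \cite{BH} and Corollary~\ref{corollary:converse}.
\end{proof}

In particular, every infinite finitely generated amenable subgroup virtually surjects onto $\Z$, so no such subgroup is simple.

\begin{question}
Can case (3) be omitted from Theorem~\ref{theorem:alternative}?
\end{question}

By the proof of the theorem, the answer is yes if the Busemann quasimorphism of the stabilizer of a boundary point is always a homomorphism.

\subsection{Entropy}

\begin{theorem}\label{theorem:entropy}
Let $H$ be a group of homeomorphisms of $\Sigma$, all of which have zero topological entropy.
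\begin{enumerate}
\item If $H$ consists of $C^1$ diffeomorphisms, then it is virtually left-orderable.
\item If $H$ is finitely generated, then it has a finite orbit, or a subgroup of finite index has a nontrivial orientation-preserving action on $\R$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $H$ preserves the orientation. A homeomorphism has positive entropy if its isotopy class, relative to a possibly empty finite invariant set, has a pseudo-Anosov piece \cite{FLP}. A subgroup of $\Mod(\Sigma)$ in which no element has such a piece is virtually a group of multitwists about a fixed multicurve \cite{Ivanov}. So after passing to finite index, the image of $H$ in $\Mod(\Sigma)$ is free abelian.

By \cite{GM}, a loxodromic element of $\Homeo_0(\Sigma)$ is isotopic to a pseudo-Anosov map relative to a finite invariant set. Hence $H\cap\Homeo_0(\Sigma)$ has no loxodromic element, and (1) follows from Theorem~\ref{theorem:diffeo}. For (2), if the image in $\Mod(\Sigma)$ is nontrivial, then $H$ surjects onto $\Z$. Otherwise we apply Corollary~\ref{corollary:line}.
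\end{proof}

\subsection{Lattices}

\begin{corollary}\label{corollary:lattices}
Let $\Gamma$ be a lattice in the group of real points of a connected almost simple algebraic group of real rank at least two. Then every homomorphism from $\Gamma$ to $\Mod(S)$ or to $\Diff^1(S)$ has finite image.
\end{corollary}
\begin{proof}
Every homomorphism from $\Gamma$ to $\Mod(\Sigma)$ has finite image \cite{FM}. After passing to finite index, we may assume that $\Gamma$ maps into $\Mod_0(S)$ or $\Diff^1_0(S)$, and that it lies in the identity component $G$ of the ambient Lie group. Haettel \cite{Haettel} proved that every isometric action of $\Gamma$ on a hyperbolic space is elliptic or parabolic. So the image has no loxodromic element, and it is left-orderable.

Suppose that the image is infinite. By the normal subgroup theorem \cite{Margulis}, the kernel is finite and central in $G$. The image is then a lattice in a connected simple Lie group with finite center and real rank at least two. Deroin and Hurtado \cite{DH} proved that no such lattice is left-orderable. This is a contradiction.
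\end{proof}

\begin{thebibliography}{99}
\bibitem{Allcock}
D. Allcock, \emph{Most big mapping class groups fail the Tits alternative}, arXiv:2012.01310.
\bibitem{AV}
J. Aramayona and F. Valdez, \emph{On the geometry of graphs associated to infinite-type surfaces}, Math. Z. {\bf 289} (2018).
\bibitem{Bavard}
J. Bavard, \emph{Hyperbolicit\'e du graphe des rayons et quasi-morphismes sur un gros groupe modulaire}, Geom. Topol. {\bf 20} (2016).
\bibitem{BW}
J. Bavard and A. Walker, \emph{The Gromov boundary of the ray graph}, Trans. Amer. Math. Soc. {\bf 370} (2018).
\bibitem{BHMMW}
J. Bowden, S. Hensel, K. Mann, E. Militon and R. Webb, \emph{Rotation sets and actions on curves}, Adv. Math. {\bf 408} (2022).
\bibitem{BHW}
J. Bowden, S. Hensel and R. Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. {\bf 35} (2022).
\bibitem{BF}
E. Breuillard and K. Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier {\bf 71} (2021).
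\bibitem{BDZ}
A. Brown, D. Damjanovi\'c and Z. Zhang, \emph{$C^1$ actions on manifolds by lattices in Lie groups}, Compos. Math. {\bf 158} (2022).
\bibitem{BFH}
A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. {\bf 196} (2022).
\bibitem{BH}
R. Burns and V. Hale, \emph{A note on group rings of certain torsion-free groups}, Canad. Math. Bull. {\bf 15} (1972).
\bibitem{Calegari}
D. Calegari, \emph{Circular groups, planar groups, and the Euler class}, Geom. Topol. Monogr. {\bf 7} (2004).
\bibitem{CC}
D. Calegari and L. Chen, \emph{Rigidity of mapping class group actions on $S^1$}, Geom. Topol. {\bf 25} (2021).
\bibitem{CR}
D. Calegari and D. Rolfsen, \emph{Groups of PL homeomorphisms of cubes}, Ann. Fac. Sci. Toulouse Math. {\bf 24} (2015).
\bibitem{CaCo}
J. Cantwell and L. Conlon, \emph{Hyperbolic geometry and homotopic homeomorphisms of surfaces}, Geom. Dedicata {\bf 177} (2015).
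\bibitem{CCMT}
P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. {\bf 17} (2015).
\bibitem{DH}
B. Deroin and S. Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.
\bibitem{DNR}
B. Deroin, A. Navas and C. Rivas, \emph{Groups, orders, and dynamics}, arXiv:1408.5805.
\bibitem{FM}
B. Farb and H. Masur, \emph{Superrigidity and mapping class groups}, Topology {\bf 37} (1998).
\bibitem{FLP}
A. Fathi, F. Laudenbach and V. Po\'enaru, Travaux de Thurston sur les surfaces, Ast\'erisque 66--67 (1979).
\bibitem{FH}
J. Franks and M. Handel, \emph{Entropy zero area preserving diffeomorphisms of $S^2$}, Geom. Topol. {\bf 16} (2012).
\bibitem{GM}
P.-A. Guih\'eneuf and E. Militon, \emph{Hyperbolic isometries of the fine curve graph of higher genus surfaces}, arXiv:2311.01087.
\bibitem{Haettel}
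T. Haettel, \emph{Hyperbolic rigidity of higher rank lattices}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 53} (2020).
\bibitem{Hyde}
J. Hyde, \emph{The group of boundary fixing homeomorphisms of the disc is not left-orderable}, Ann. of Math. {\bf 190} (2019).
\bibitem{Ivanov}
N. Ivanov, Subgroups of Teichm\"uller Modular Groups, Transl. Math. Monogr. 115, Amer. Math. Soc. (1992).
\bibitem{LL}
J. Lanier and M. Loving, \emph{Centers of subgroups of big mapping class groups and the Tits alternative}, arXiv:1904.10060.
\bibitem{Margulis}
G. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer (1991).
\bibitem{McCarthy}
J. McCarthy, \emph{A ``Tits-alternative'' for subgroups of surface mapping class groups}, Trans. Amer. Math. Soc. {\bf 291} (1985).
\bibitem{Morris}
D. Witte Morris, \emph{Amenable groups that act on the line}, Algebr. Geom. Topol. {\bf 6} (2006).
\bibitem{Pommerenke}
Ch. Pommerenke, Boundary Behaviour of Conformal Maps, Springer (1992).
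\bibitem{Rasmussen}
A. Rasmussen, \emph{Uniform hyperbolicity of the graphs of nonseparating curves via bicorn curves}, Proc. Amer. Math. Soc. {\bf 148} (2020).
\bibitem{Richards}
I. Richards, \emph{On the classification of noncompact surfaces}, Trans. Amer. Math. Soc. {\bf 106} (1963).
\bibitem{SW}
H. Short and B. Wiest, \emph{Orderings of mapping class groups after Thurston}, Enseign. Math. {\bf 46} (2000).
\bibitem{Thurston}
W. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology {\bf 13} (1974).
\end{thebibliography}

\end{document}
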